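\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\begin{document}

\title{Geometric RSK on the cylinder, $\beta$-ensembles and the spectrum of the log-gamma polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a correspondence of geometric RSK type for arrays with a translation symmetry,
and use it to exhibit a $\beta$-ensemble inside the log-gamma polymer for every $\beta>0$.
When the $m\times n$ weight matrix is extended to a half-infinite cylinder, its partition function
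is almost surely equal to $\sum_l\xi_l\lambda_l$. Here the $\xi_l$ are independent gamma variables
of shape $\beta/2$, and the $\lambda_l$ are the eigenvalues of the transfer matrix around the cylinder.
The eigenvalues are independent of the $\xi_l$ and form the hard edge of a general $\beta$ Cauchy chain.
For $\beta=2$ they are determinantal, so the free fermions behind the Fredholm determinant formula
for the polymer are functions of its weights. For symmetric arrays we obtain squared Gaussians and
the hard edge of a Pfaffian ensemble. The limit $\beta\to0$ gives the exact free energy of
non-intersecting polymers in a time-periodic environment of any period. For long periods
their density converges to the square of the Hastings--McLeod solution of Painlev\'e II.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The log-gamma polymer \cite{s} is the basic solvable lattice model of the KPZ class at positive
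temperature. Its partition function $Z$ is the sum, over directed paths across an $m\times n$ matrix
of independent inverse gamma weights, of the product of the weights on the path.
The law of $Z$ was found in \cite{cosz} by means of the geometric RSK correspondence.
O'Connell, Sepp\"al\"ainen and Zygouras \cite{osz} traced this to two properties of the correspondence,
preservation of volume and an energy identity. Following Baik and Rains \cite{br}, they also
began to study inputs with symmetries.

At zero temperature, RSK turns the weights into the eigenvalues of a random matrix.
Geometric RSK produces a Whittaker measure instead, for which no determinantal structure is known.
Nevertheless $\E e^{-sZ}$ is a Fredholm determinant \cite{bcr}, as it is for the KPZ equation \cite{acq},
and much work has gone into locating the free fermions responsible.
Borodin \cite{b} and Borodin and Gorin \cite{bg} matched Laplace transforms of KPZ models
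with averages over Macdonald measures and over the Airy point process.
Imamura and Sasamoto \cite{is} and Cafasso and Claeys \cite{cc} found signed determinantal measures.
Imamura, Mucciconi and Sasamoto \cite{ims1,ims2} gave a bijection relating $q$-Whittaker measures
to periodic and free boundary Schur measures, from which the polymer is reached by a limit in distribution.
In none of these works is the point process a function of the weights of the polymer.

In this paper we obtain it as such a function, and as one member of a family indexed by $\beta>0$.
We impose a translation symmetry on the input. The $m\times n$ matrix becomes the first
block of a half-infinite cylinder, and the shape parameters increase by $\beta/2$ from each block to the next.
Let $Z_k$ be the partition function of paths which start at the first entry and go $k$ times around the
cylinder, so that $Z_1=Z$. Let $\Xi(s)$ be the generating function of families of disjoint closed paths.
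Our main result, Theorem \ref{main}, says that almost surely
\begin{equation}\label{intro}
\Xi(s)=\prod_{l\ge1}(1+s\lambda_l),\qquad Z_k=\sum_{l\ge1}\xi_l\lambda_l^k\quad(k\ge1),
\end{equation}
where

(a) the $\xi_l$ are independent gamma variables of shape $\beta/2$, independent of $(\lambda_l)$,

(b) the points $1/\lambda_l$ are the hard edge limit of an explicit $\beta$-ensemble, and

(c) for $\beta=2$ they form a determinantal process with a Meijer $G$ kernel.

\noindent
For $m=n=1$ this is a hard edge counterpart of the theorem of Dumitriu and Edelman \cite{de}
on tridiagonal matrices; compare \cite{rr}. In general it is a theorem of the same kind for a
two-dimensional lattice. We allow inhomogeneous row and column parameters, provided that those
of each kind differ by less than $\beta/2$. The known formula for $\E e^{-sZ}$ is used once,
to fix the scale constant in (c), so we do not claim an independent proof of that formula.

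We give two further results. The first is a version of \eqref{intro} for symmetric arrays,
where for $\beta=2$ the $\xi_l$ are squared Gaussians and the ensemble is Pfaffian.
It is a pathwise lattice analogue of the identity between the half-line KPZ equation and the GOE
in \cite{bbcw}. The second uses the freedom in $\beta$. As $\beta\to0$ the weights become identically
distributed, and we find that the free energy of disjoint paths around the cylinder is the derivative
of $\log\E e^{-sZ}$ in the shape parameter. For $m=n=1$ this is a known solvable disordered chain of
Dyson's type \cite{dy,ls,mtw}. For $m=n\to\infty$ it shows that the logarithmic derivative of the
Tracy--Widom distribution is the pressure of a gas of polymers.

Several ingredients come from elsewhere. The cylinder, with parameters that shift at each turn,
is that of the skew RSK correspondence \cite{ss,ims1}. Our correspondence is an inverse spectral
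transform, extending those of the Stieltjes string and the cubic string \cite{kls}.
It acts on totally positive elements of a loop group \cite{lp}, and its outputs are the coordinates
on spaces of monopoles from \cite{fkmm}. The functions in our energy and product identities are closely
related to the superpotential and the boundary equation in \cite{bdf}. Cauchy chains with $\beta=2$,
and their Meijer $G$ kernels, were introduced in \cite{bgs,bb}.

The paper is organized as follows.

$\bullet$ Section \ref{chain} defines the Cauchy chains and computes their hard edge for $\beta=2$.

$\bullet$ Section \ref{rsk} constructs the correspondence. We show that it is a bijection with constant
Jacobian, and prove the identities which bring in the Cauchy chains.

$\bullet$ Section \ref{poly} applies it to inverse gamma weights and proves the main theorem.

$\bullet$ Section \ref{sym} treats symmetric arrays.

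$\bullet$ Section \ref{dyson} takes the limit $\beta\to0$ and derives the connection with Painlev\'e II.

\section{Cauchy chains and patterns}\label{chain}

Throughout, $m,n\ge1$, $N=m+n$, $\gamma=\beta/2>0$ and $\iota=\sqrt{-1}$.
We fix positive parameters $\theta_1,\dots,\theta_m$ and $\hat\theta_1,\dots,\hat\theta_n$ with
\begin{equation}\label{par}
|\theta_i-\theta_{i'}|<\gamma,\qquad|\hat\theta_j-\hat\theta_{j'}|<\gamma .
\end{equation}
The homogeneous polymer satisfies this for every $\beta$.

Let $d$ be a multiple of $mn$. Put $d_r=rd/n$ for $0\le r\le n$ and $d_r=(N-r)d/m$ for $n\le r\le N$.
A {\em pattern} $x$ consists of rows $0<x_{r,1}<\dots<x_{r,d_r}$, $1\le r\le N-1$.
Write $L_r=\prod_lx_{r,l}$, with $L_0=L_N=1$, and let $\Delta$ denote the Vandermonde determinant. Define
\begin{align*}
F(x)&=\prod_{r=1}^{N-1}\Delta(x_r)^2\prod_{r=1}^{N-2}\prod_{l,l'}\frac1{x_{r,l}+x_{r+1,l'}},\\
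W(x)&=\Big(F(x)\prod_{r\ne n}L_r\Big)^{\gamma}\,
\prod_{j=1}^n\Big(\frac{L_j}{L_{j-1}}\Big)^{\hat\theta_j}
\prod_{i=1}^m\Big(\frac{L_{n+i-1}}{L_{n+i}}\Big)^{\theta_i}.
\end{align*}
The {\em Cauchy chain} is the probability measure proportional to $W(x)\prod dx_{r,l}/x_{r,l}$ on patterns
with $x_{n,d}\le1$. For $m=n=1$ it is a $\beta$-Jacobi ensemble.

\begin{lem}\label{fin}
The measure $W(x)\prod dx_{r,l}/x_{r,l}$ is finite on $\{x_{n,d}\le1\}$.
\end{lem}

\begin{proof}
Let $f(\theta,\delta)=\theta\delta+\gamma\delta(\delta-1)/2$. For $k\in\Z^{N-1}$, with $k_0=k_N=0$, put
$$\mathcal E(k)=\sum_jf(\hat\theta_j,k_j-k_{j-1})+\sum_if(\theta_i,k_{n+i-1}-k_{n+i}).$$
If $k\ge0$, this is the degree of homogeneity of $W$ for rows of lengths $k_r$.
For $0\le\theta<\gamma$ and $\delta\in\Z$ we have $f(\theta,\delta)\ge0$, strictly if $\delta<0$.
Subtracting $\min\theta$ from the $\theta_i$ and $\min\hat\theta$ from the $\hat\theta_j$ lowers
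$\mathcal E(k)$ by $(\min\theta+\min\hat\theta)k_n$. Hence \eqref{par} gives $\mathcal E(k)>0$ whenever
$k\ne0$ and $k_n\ge0$. Also, with ${\bf d}=(d_r)$, we have
$\mathcal E(k)-\mathcal E({\bf d})=\mathcal E(k-{\bf d})$ if $k_n=d$.

Fix an ordering $z_1<z_2<\cdots$ of all the entries, say with $z_{l_0}=x_{n,d}$.
Let $k^l$ count the entries of each row among $z_1,\dots,z_l$. Since $|z-z'|\le\max(z,z')\le z+z'$,
$$W\le z_{l_0}^{\mathcal E({\bf d})}\prod_{l<l_0}(z_l/z_{l+1})^{\mathcal E(k^l)}
\prod_{l\ge l_0}(z_l/z_{l+1})^{\mathcal E(k^l-{\bf d})}.$$
All the exponents are positive, so the right side is integrable.
\end{proof}

Let $Z$ be the partition function from $(1,1)$ to $(m,n)$ when the reciprocals of the weights are
independent gamma variables of shapes $\theta_i+\hat\theta_j$ and rate one.
We recall from \cite{cosz}, see also \cite[Corollary 3.9]{osz}, that for $n\ge m$, $s>0$ and $\delta>\max\theta_i$,
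\begin{equation}\label{lap}
\E e^{-sZ}=\frac1{(2\pi\iota)^mm!}\int_{(\delta+\iota\R)^m}
\prod_is^{\theta_i-u_i}\,\frac{\prod_{i,i'}\Gamma(u_i-\theta_{i'})}{\prod_{i\ne i'}\Gamma(u_i-u_{i'})}
\prod_{i,j}\frac{\Gamma(u_i+\hat\theta_j)}{\Gamma(\theta_i+\hat\theta_j)}\,du .
\end{equation}
Define the kernel
\begin{equation}\label{K}
K(x,y)=\frac1{(2\pi\iota)^2}\oint\!\!\oint\frac{x^uy^v}{u+v}
\prod_{i=1}^m\frac{\Gamma(\theta_i-u)}{\Gamma(\theta_i+v)}
\prod_{j=1}^n\frac{\Gamma(\hat\theta_j-v)}{\Gamma(\hat\theta_j+u)}\,du\,dv .
\end{equation}
Both contours are the boundary of $\{\Re u\ge\epsilon,\ |\Im u|\le1\}$, where $\epsilon>0$ is smaller
than all the parameters. The reference measure is $dx/x$. Kernels of this form appear in \cite{bb}.

\begin{prop}\label{two}
Let $\beta=2$ and $\sigma_d=(d/m)^m(d/n)^n$. Under the Cauchy chain, as $d\to\infty$, the points
$\sigma_dx_{n,l}$ converge in law, as a point process on $[0,\infty)$, to the determinantal process with kernel $K$.
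Moreover, for $s>0$,
$$\E\prod_l\Big(1+\frac s{\sigma_dx_{n,l}}\Big)^{-1}\to\E e^{-sZ}.$$
\end{prop}

\begin{proof}
The statement is symmetric under exchange of $(m,\theta)$ and $(n,\hat\theta)$, so let $n\ge m$.
In deriving contour integrals for finite $d$ we may assume that the $\theta_i$ are distinct, and also the
$\hat\theta_j$. Indeed the bound in Lemma \ref{fin} shows that the chain depends continuously on them. Put
$$A=\{\theta_i+k:\ 0\le k<d/m\},\qquad B=\{\hat\theta_j+k:\ 0\le k<d/n\}.$$

We first integrate out the rows $r<n$. Let $\Psi_1(x)=\Delta(x)\prod x_l^{\hat\theta_1}$ and
$$\Psi_{r+1}(x)=\prod_lx_l^{\hat\theta_{r+1}}\int\Psi_r(y)\,
\frac{\Delta(x)\Delta(y)}{\prod(x_l+y_{l'})}\prod_{l'}y_{l'}^{-\hat\theta_{r+1}}dy_{l'} .$$
We claim that $\Psi_r$ is proportional to $\det[x_l^{\hat\theta_j+k}]$, with $j\le r$ and $0\le k<d/n$.
This is clear for $r=1$. The fraction in the integral is, up to sign, the determinant with columns
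$1/(x+y_{l'})$ and $1,x,\dots,x^{d/n-1}$. After expanding $\Psi_r$, each column of the first kind is integrated
against $y^\tau dy$, where $\tau=\hat\theta_j-\hat\theta_{r+1}+k\in(-1,d/n)$ is not an integer.
Column operations replace it by $(-x/y)^{\ce\tau}/(x+y)$, whose integral is a nonzero multiple of $x^\tau$.
This proves the claim. The rows $r>n$ are treated alike, and row $n$ has density proportional to
\begin{equation}\label{bio}
\det[x_l^\tau]_{\tau\in A}\,\det[x_l^{\hat\tau}]_{\hat\tau\in B}\ \prod_l dx_l/x_l\qquad\text{on }(0,1)^d.
\end{equation}

The Gram matrix of this biorthogonal ensemble is the Cauchy matrix $[1/(\tau+\hat\tau)]$.
Inverting it, as in \cite{bp}, gives the correlation kernel
$$\frac1{(2\pi\iota)^2}\oint\!\!\oint\frac{x^uy^v}{u+v}
\prod_{\tau\in A}\frac{\tau+v}{\tau-u}\prod_{\hat\tau\in B}\frac{\hat\tau+u}{\hat\tau-v}\,du\,dv.$$
This is \eqref{K} with the extra factor $\chi_d(-v)/\chi_d(u)$, where
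$$\chi_d(u)=\frac{\prod_i\Gamma(\theta_i+d/m-u)}{\prod_j\Gamma(\hat\theta_j+d/n+u)},\qquad
\sigma_d^u\,\frac{\chi_d(u)}{\chi_d(0)}\to1 .$$
On the contour, $|\sigma_d^{-u}\chi_d(0)/\chi_d(u)|\le C(C+C|u|/d)^{N|u|}$, while the gamma factors of \eqref{K}
which contain $u$ are at most $C(C/|u|)^{N|u|}$ in total. The same holds for $v$.
So the rescaled kernels converge to $K$, and for large $d$ they are bounded by $C(xy)^\epsilon$ on any given bounded set.
The first assertion follows.

By Andr\'eief's identity, $\E\prod x_l/(x_l+s)$ is a ratio of Gram determinants, with $x^\tau$ replaced by
$\phi_\tau=x^{\tau+1}/(x+s)$ in the numerator. Since $\phi_\tau+s\phi_{\tau-1}=x^\tau$, row operations restore
$x^\tau$ except in the $m$ rows $\tau=\theta_i$. In these rows write
$$\phi_{\theta_i}=\frac1{2\pi\iota}\int_{\delta+\iota\R}\frac{\pi s^{\theta_i-u_i}}{\sin\pi(u_i-\theta_i)}\,x^{u_i}\,du_i,
\qquad\max\theta<\delta<\min\theta+1 .$$
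Let $A'=A\setminus\{\theta_1,\dots,\theta_m\}$. The remaining ratio of Cauchy determinants is
\begin{equation}\label{rat}
\frac{\Delta(u)}{\Delta(\theta)}\prod_{i=1}^m\ \prod_{\tau\in A'}\frac{\tau-u_i}{\tau-\theta_i}
\prod_{\hat\tau\in B}\frac{\hat\tau+\theta_i}{\hat\tau+u_i}.
\end{equation}
It is antisymmetric in $u$, so $\prod_i1/\sin\pi(u_i-\theta_i)$ can be replaced by
\begin{equation}\label{trig}
\frac1{m!}\det\Big[\frac1{\sin\pi(u_i-\theta_{i'})}\Big]
=\frac{\prod_{i<i'}\sin\pi(u_i-u_{i'})\sin\pi(\theta_{i'}-\theta_i)}{m!\prod_{i,i'}\sin\pi(u_i-\theta_{i'})}.
\end{equation}
By the reflection formula, the result is \eqref{lap} with the extra factor $\prod_i\chi_d(u_i)/\chi_d(\theta_i)$.
Now replace $s$ by $s/\sigma_d$ and let $d\to\infty$. To justify the limit, note that since $n\ge m$ there is $l_0$,
independent of $d$, such that the $(l+l_0)$th smallest element of $A'$ exceeds the $l$th smallest
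element of $B$ by at least $2\delta$. Hence the products over $A'$ and $B$ in \eqref{rat} are bounded by a fixed polynomial
in $|u_i|$. The factors of \eqref{trig} which contain $u$ are $O(e^{-\pi\sum|\Im u_i|})$, so dominated convergence applies.
\end{proof}

\section{Geometric RSK correspondence on the cylinder}\label{rsk}

The {\em depth} of $(i,j)\in\Z^2$ is $h(i,j)=\ce{j/n}-\ce{i/m}$. Let $\mathcal D=\{h\ge0\}$, a half-plane bounded
by a staircase. The {\em cylinder} is $\mathcal D$ modulo translation by $(m,n)$.
It has one $m\times n$ {\em block} of each depth, and the block of depth $0$ is $[1,m]\times[1,n]$.
Give the sites of the cylinder positive weights $w_{ij}=1/a_{ij}$.

Paths have steps $(1,0)$ and $(0,1)$, and the weight of a path is the product of the weights of its sites.
Let $Z_k$ be the total weight of the paths in $\mathcal D$ from $(1,1)$ to $(km,kn)$.
Thus $Z_1$ is the usual partition function of the first block.
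A {\em loop} is a closed path with $N$ sites on the cylinder. Let
$$\Xi(s)=\sum_{k\ge0}e_ks^k,$$
where $e_k$ is the total weight of the sets of $k$ disjoint loops.
Finally, extend $\theta$ and $\hat\theta$ periodically and put
$$\vartheta_{ij}=\theta_i+\hat\theta_j+\gamma h(i,j).$$

We also label the sites by a {\em level} $r\in\Z/N$ and a {\em position} $p\ge1$. The site $(r,p)$ is
$$(i,j)=(m+1-p,\ p+r)\quad\text{if }0\le r\le n,\qquad(i,j)=(1-p+r-n,\ p)\quad\text{if }n\le r\le N.$$
The levels are the anti-diagonals, and each step of a path raises the level by one.
We write $a_{r,p}$ and $\vartheta_{r,p}$ accordingly. Define
$$D_r(p)=\sum_{v=0}^{r-1}\Big\lfloor\frac{p+v}n\Big\rfloor\quad(r\le n),\qquad
D_r(p)=\sum_{v=0}^{N-r-1}\Big\lfloor\frac{p+v}m\Big\rfloor\quad(r\ge n).$$
Then $D_n(p)=p$ and $D_r(d)=d_r$, and the depth of $(r,p)$ is
\begin{equation}\label{depth}
h_{r,p}=\ce{p/m}+\ce{p/n}-2+D_r(p)-D_r(p-1).
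\end{equation}
In this section we keep only the positions $p\le d$, and write $Z_k^{(d)}$ and $\Xi^{(d)}$ for the
corresponding partition functions.

Let $E_r(a)$, $1\le r<N$, be the $N\times N$ identity matrix with the extra entry $a$ at $(r,r+1)$.
Let $E_0(a)$ have the extra entry $at$ at $(N,1)$, where $t$ is an indeterminate. Set
$$G=C_1C_2\cdots C_d,\qquad C_p=E_0\,(E_1E_2\cdots E_{n-1})\,(E_{N-1}E_{N-2}\cdots E_{n+1})\,E_n,$$
where $E_r$ has argument $a_{r,p}$ in $C_p$. Let $Q_r$ be the minor of $G$ with rows and columns $r+1,\dots,N$, so that
$Q_0=Q_N=1$. Let $R_r$ be the same minor with row $r+1$ replaced by row $r$.
We regard $Q_r$ and $R_r$ as polynomials in $s=(-1)^{N-r-1}t$. The correspondence $T:a\mapsto(x,\xi)$ is defined by
\begin{equation}\label{defT}
Q_r=\prod_{l=1}^{d_r}(1+sx_{r,l}),\qquad\frac{R_r}{Q_r}=\sum_{l=1}^{d_r}\frac{\xi_{r,l}}{1+sx_{r,l}},
\qquad1\le r\le N-1 .
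\end{equation}
Note that $2\sum d_r=Nd$. For example, if $m=n=d=1$ then $x=a_{0,1}a_{1,1}$ and $\xi=a_{1,1}$.

\begin{thm}\label{vp}
The map $T$ is well defined, and is a diffeomorphism from $(\R_{>0})^{Nd}$ onto the set of pairs $(x,\xi)$
where $x$ is a pattern and all $\xi_{r,l}>0$. Its Jacobian in logarithmic variables is a nonzero constant.
\end{thm}

\begin{thm}\label{bi}
If $T(a)=(x,\xi)$, then
\begin{gather}
\sum_pa_{r,p}=\sum_l\xi_{r,l}\quad(r\ne0),\qquad
\prod_{r,p}a_{r,p}^{\vartheta_{r,p}}=W(x)\prod_{r,l}\xi_{r,l}^\gamma,\label{en}\\
\Xi^{(d)}(s)=\prod_l(1+s/x_{n,l}),\qquad Z_k^{(d)}=\sum_l\xi_{n,l}\,x_{n,l}^{-k}\quad(k\ge1).\label{gr}
\end{gather}
\end{thm}

The proofs follow three lemmas. We build $G$ one factor at a time from the left, and use the notation $Q_r,R_r$
also for the partial products. A factor $E_0$ changes none of these minors. A factor $E_r(a)$ with $r\ne0$
changes only $(Q,R)=(Q_r,R_r)$, into $(Q',R')=(Q+a\tilde Q,R+a\tilde R)$.
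Here the tilde means that column $r+1$ is replaced by column $r$. The Desnanot--Jacobi identity gives
\begin{equation}\label{dj}
Q\tilde R-R\tilde Q=Q_{r-1}Q_{r+1},\qquad\text{and hence}\qquad QR'-RQ'=a\,Q_{r-1}Q_{r+1}.
\end{equation}
This is the local move of our correspondence. The variable of $Q_{r\pm1}$ here is $-s$.

\begin{lem}\label{deg}
After the factor $(r,p)$, the polynomial $Q_r$ has non-negative coefficients, constant term $1$ and degree $D_r(p)$.
For $r=n$ its leading coefficient is the product of all $a_{v,p'}$ with $p'\le p$.
For the full product, the leading coefficient of $Q_r$ is the product of the $a_{ij}$ with
$j\equiv1,\dots,r\pmod n$ if $r\le n$, and with $i\equiv r-n+1,\dots,m\pmod m$ if $r\ge n$.
\end{lem}

\begin{proof}
By Cauchy--Binet, a minor of size $N-r$ with rows $I$ and columns $I'$ is a sum over {\em histories}.
A history starts with particles at the points $I$ of the ring $\Z/N$ and ends with particles at $I'$.
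Each factor $E_v(a)$ in turn allows a particle at $v$ to jump to $v+1$, if that point is empty.
The jump has weight $a$, or $as$ if $v=0$; the sign in $s$ accounts for the cyclic reordering.
In particular all such minors have non-negative coefficients in $s$.
Exchanging particles with holes and reflecting the ring exchanges $m$ with $n$ and level $v$ with level $N-v$.
So we may assume $r\le n$.

A history for $Q_r$ has the same number $k$ of jumps on each level. Let $p(v,l)$ be the position of the $l$th
jump on level $v$. Arrivals and departures at each point must alternate, which means that
\begin{equation}\label{int}
\begin{aligned}
p(v,l)&\le p(v+1,l)<p(v,l+1)&&(0\le v<r),\\
p(v+1,l)&<p(v,l)\le p(v+1,l+1)&&(r\le v<n),\\
p(v+1,l)&\le p(v,l)<p(v+1,l+1)&&(n\le v<N).
\end{aligned}
\end{equation}
The last jump is on level $r$. From \eqref{int} we get the chains
\begin{equation}\label{ch}
p(0,l)=p(N,l)\le\dots\le p(n,l)<\dots<p(r,l)<p(r-1,l+1)<\dots<p(0,l+r).
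\end{equation}
Let $\pi_l=l+(n-r)\fl{(l-1)/r}$, the $l$th positive integer congruent to one of $1,\dots,r$ modulo $n$.
Since $p(0,l)\ge l$, the chains give $p(0,l)\ge\pi_l$ and $p(r,l)\ge\pi_l+n-r$.
Equality holds for the history in which $p(v,l)$ equals
$$\pi_{l+v}-v\quad(v\le r),\qquad\pi_l+n-v\quad(r\le v\le n),\qquad\pi_l\quad(v\ge n).$$
So the degree is $\#\{l:\pi_l+n-r\le p\}=D_r(p)$. For $r=n$ and $k=p$, every site with position at most $p$ is used.

For $k=d_r$ and the full product, the bounds $l\le p(v,l)\le d-k+l$ leave no slack in \eqref{ch}.
So the displayed history is the only one. On each level it uses exactly the $d_r$ sites with $j\equiv1,\dots,r$.
\end{proof}

\begin{lem}\label{pos}
At each stage the zeros of $Q_r$ are negative and simple, and $R_r$ has signs $+,-,+,\dots$ at these zeros,
counted from the origin.
\end{lem}

\begin{proof}
Use induction and \eqref{dj}, whose right side is positive for $s\le0$.
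At the zeros of $Q$, the polynomial $Q'$ has signs $-,+,\dots$, and $Q'(0)=1$.
Since $\deg Q'\le\deg Q+1$, it has exactly one zero in each of the bounded intervals cut out by $0$ and the zeros of $Q$.
A remaining zero is real, hence negative, and so lies beyond them.
At the zeros of $Q'$, the sign of $R'$ is that of $Q$, namely $+,-,\dots$.
\end{proof}

Write $G=UDV$, where $U$ is upper unipotent, $V$ is lower unipotent and $D={\rm diag}(Q_{r-1}/Q_r)$.
Then $U_{r,r+1}=R_r/Q_r$ and $V_{r+1,r}=\tilde Q_r/Q_r$.

\begin{lem}\label{inf}
As $t\to\infty$, $U\to1$ and $V$ stays bounded. The map $a\mapsto G$ is injective.
\end{lem}

\begin{proof}
Let $\I\subset GL_N(\C[[1/t]])$ consist of the matrices which are lower triangular at $t=\infty$.
Then $E_r(a)\in\I\varsigma_r\I$ for $a\ne0$. Here $\varsigma_r$ is the matrix of the transposition $(r,r+1)$, and $\varsigma_0$
has the entries $t$ at $(N,1)$ and $1/t$ at $(1,N)$. We use the following facts on the affine Bruhat decomposition \cite{im}.
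The double cosets $\I\omega\I$ are disjoint; $\I\omega\I\varsigma_r\I=\I\omega\varsigma_r\I$ if $\omega\varsigma_r$ is longer than $\omega$;
and $t^\mu={\rm diag}(t^{\mu_i})$ has length $\sum_{i<j}|\mu_i-\mu_j|$.

The product of the $\varsigma_r$ in the order of $C_p$ permutes $\{1,\dots,n\}$ cyclically with one entry $1/t$,
and $\{n+1,\dots,N\}$ cyclically with one entry $t$. Its $d$th power is $t^\mu$, where $\mu_i=-d/n$ for $i\le n$ and
$\mu_i=d/m$ for $i>n$. This has length $Nd$, so our word is reduced and $G=I_1t^\mu I_2$ with $I_1,I_2\in\I$.

Each element of $\I$ is an upper unipotent matrix equal to $1$ at $\infty$, times a lower triangular element of $\I$.
As $\mu$ is non-decreasing, the upper factor of $I_2$ can be moved to the left of $t^\mu$ and absorbed in $I_1$.
The lower factor of the result can then be moved to the right. Thus $G=Ut^\mu B$ with $U(\infty)=1$ and $B\in\I$
lower triangular, which is the first claim.

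If $G'E_r(a)=G''E_r(a')$ with $G',G''$ in the double coset of the word without its last letter,
then $G''=G'E_r(a-a')$ forces $a=a'$. Injectivity follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vp}]
The lemmas show that \eqref{defT} defines a pattern $x$ and positive numbers $\xi_{r,l}$, which depend smoothly on $a$.

We claim that $G$ is given by a formula which is continuous on the whole set of pairs $(x,\xi)$.
Column $r+1$ of $U$ consists of polynomials divided by $Q_r$. For $i<r$, the minor of $G$ with rows $i,r,r+2,\dots,N$
and columns $r,\dots,N$ equals $Q_{r-1}(U_{i,r}U_{r,r+1}-U_{i,r+1})$.
The zeros of $Q_{r-1}$ and $Q_r$ lie on opposite half-lines in $t$.
So $U_{i,r+1}$ has the same residues as $U_{i,r}R_r/Q_r$ at the zeros of $Q_r$.
Together with $U(\infty)=1$, this determines the columns of $U$ one after another.
The transposed argument determines $V$. Indeed $V$ is bounded at $\infty$, $V(0)=1$ because $G(0)$ is upper unipotent,
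and $\tilde Q_r=-Q_{r-1}Q_{r+1}/R_r$ at the zeros of $Q_r$. This proves the claim, and $T$ is injective by Lemma \ref{inf}.

Next write
$$\omega=\bigwedge_{r,l}d\log x_{r,l}\wedge d\log\xi_{r,l}=\mathcal J\bigwedge_{r,p}d\log a_{r,p}.$$
The form $\omega$ is symmetric in the pairs of each row, so $\mathcal J$ is a rational function on $(\mathbb{CP}^1)^{Nd}$.
We show that it has no polar divisor. Pass to a normal finite cover on which the $x_{r,l}$ are rational functions.
Consider a prime divisor on it, with local equation $\pi=0$ at a general point.
Each $d\log f$ is a constant multiple of $d\pi/\pi$ plus a regular form, so $\omega$ has at most a simple pole.
Over $\{a_{r,p}=0\}$ or $\{a_{r,p}=\infty\}$, the form $\bigwedge d\log a$ has exactly a simple pole, so $\mathcal J$ is regular there.

Over a divisor of $(\C^*)^{Nd}$, a pole of $\mathcal J$ would produce a pole of $\omega$, whatever the ramification.
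On such a divisor the $x_{r,l}$ are units, because $Q_r(0)=1$ and the leading coefficients are monomials.
In $\omega$ we may replace $\xi_{r,l}$ by
\begin{equation}\label{y}
y_{r,l}=R_r(-1/x_{r,l})=\xi_{r,l}\prod_{l'\ne l}(1-x_{r,l'}/x_{r,l}),
\end{equation}
which is regular. If all $y_{r,l}$ are units, then $\omega$ is regular.
If $y_{r,l}$ vanishes on the divisor, then by \eqref{dj} so does $1+x_{r,l}/x_{r',l'}$ for some $r'=r\pm1$ and $l'$.
Then $d\log(x_{r,l}/x_{r',l'})$ is $\pi$ times a form with at most a logarithmic pole.
Substituting it for $d\log x_{r,l}$ shows again that $\omega$ is regular.
So $\mathcal J$ is constant, and it is nonzero because $T$ is injective.

The image of $T$ is therefore open. Suppose that $T(a)$ converges along a sequence to some pair $(x,\xi)$.
Then $G$ converges. The sums $\sum_pa_{r,p}$ are coefficients of entries of $G$, so they are bounded.
Also $\prod a_{r,p}=L_n$ has a positive limit. Hence $a$ stays in a compact subset of $(\R_{>0})^{Nd}$, and the image is closed.
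The set of pairs is connected, so $T$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bi}]
The first identity in \eqref{en} is \eqref{defT} at $s=0$.

For the second, define $x$, $L_r$ and $y_{r,l}=R_r(-1/x_{r,l})$ at each stage of the product, and put
$$\mathcal F=\prod_r\Big(L_r^{\deg Q_r-1}\prod_l|y_{r,l}|\Big)\prod_r\prod_{l,l'}\frac1{x_{r,l}+x_{r+1,l'}}.$$
Initially $\mathcal F=1$, and at the end $\mathcal F=F(x)\prod\xi_{r,l}$ by \eqref{y}.
Consider the move at $(r,p)$. Let $D,D'$ be the degrees of $Q,Q'$ and $L,L'$ their leading coefficients.
Let $\rho$ be the product of the distances between old and new entries of row $r$, and let
$\alpha=D+D'-1-\deg(Q_{r-1}Q_{r+1})$.
Multiplying \eqref{dj} over the zeros of $Q$, we find that the factors of $\mathcal F$ which involve row $r$ have product
$a^DL^\alpha/\rho$ before the move. Using the zeros of $Q'$, we find $a^{D'}L'^\alpha/\rho$ after it.
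So the move multiplies $\mathcal F$ by
$$a_{r,p}^{D_r(p)-D_r(p-1)}(L'/L)^\alpha .$$
For $r<n$ we have $\alpha=D_r(p)+D_r(p-1)-1-D_{r-1}(p)-D_{r+1}(p-1)=-1$, and likewise for $r>n$.
For $r=n$ we have $\alpha=\ce{p/m}+\ce{p/n}-2$ and $L'/L=\prod_va_{v,p}$. By \eqref{depth},
$$F(x)\prod_{r,l}\xi_{r,l}\prod_{r\ne n}L_r=\prod_{r,p}a_{r,p}^{h_{r,p}}.$$
By Lemma \ref{deg}, $L_j/L_{j-1}$ is the product of $a$ over the columns congruent to $j$, and $L_{n+i-1}/L_{n+i}$ is the product
over the rows congruent to $i$. This proves \eqref{en}.

Let $A_r={\rm diag}(a_{r,1},\dots,a_{r,d})$, let $\Sigma=[1_{p\le p'}]$, and put
\begin{equation}\label{H}
H=(A_0\Sigma)\cdots(A_{n-1}\Sigma)\,(A_n\Sigma^{\sf T})\cdots(A_{N-1}\Sigma^{\sf T}).
\end{equation}
The minors of $\Sigma$ are the indicators of interlacing, so \eqref{int} with $r=n$ gives $Q_n=\det(1+sH)$.
A path steps from $(r,p)$ to $(r+1,p)$ or $(r+1,p-1)$ if $r<n$, and to $(r+1,p)$ or $(r+1,p+1)$ if $r\ge n$.
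So the transfer matrix $M$ of one turn is the conjugate of $(H^{\sf T})^{-1}$ by ${\rm diag}((-1)^p)$.
It is a product of bidiagonal matrices, and Cauchy--Binet gives $\Xi^{(d)}=\det(1+sM)$. This is the first identity in \eqref{gr}.

For the last identity, let $z$ be the vector such that $Gz$ is column $n+1$ of $U$. Then $z_1=\dots=z_n=0$.
Extend all vectors by the rule $z_{l+N}=tz_l$. Then $E_r(a)$ adds $a$ times coordinate $l+1$ to coordinate $l$, for each $l\equiv r$.
Apply the factors of $G$ to $z$ one by one, and let $\phi(i,j)$ be coordinate $i+j-m$ when the factor of the site $(i,j)$ is reached.
Factors of adjacent levels alternate, so
$$\phi(i,j-1)=\phi(i-1,j)+a_{ij}\phi(i,j).$$
Here $\phi(i-1,j)$ is to be read as $0$ if that site has position $d+1$, since $z_1=\dots=z_n=0$.
At the wall, $\phi(i,0)=(Gz)_{i-m}=\delta_{i1}/t$ for $1\le i\le m$. Also $\phi(m,n)=(Gz)_n=R_n/Q_n$.
Thus $\psi(i,j)=(-1)^i\phi(i,j)$ satisfies
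$$\psi(i,j)=w_{ij}\big(\psi(i,j-1)+\psi(i-1,j)\big),\qquad\psi(i+m,j+n)=-s\,\psi(i,j),$$
with $s=(-1)^{m-1}t$. For large $|s|$ we can iterate the recursion, and obtain
$R_n/Q_n=s^{-1}\sum_{k\ge1}(-s)^{1-k}Z_k^{(d)}$. Comparison with \eqref{defT} completes the proof.
\end{proof}

\section{Inverse gamma weights and the spectrum of the polymer}\label{poly}

From now on the $a_{ij}$ on the whole cylinder are independent gamma variables of shapes $\vartheta_{ij}$ and rate one.
Then $Z_1=Z$ is the partition function of the log-gamma polymer, whatever the value of $\beta$.
Let $e_k^\circ$ be the value of $e_k$ for the deterministic array $a^\circ_{r,p}=\gamma Np/(mn)$.
Let ${\sf e}_k$ denote the elementary symmetric functions.

\begin{thm}\label{main}
Let $\beta>0$ and assume \eqref{par}.

{\rm (a)} Almost surely there are unique $\lambda_1>\lambda_2>\dots>0$ and $\xi_1,\xi_2,\ldots>0$ such that
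$$\Xi(s)=\prod_l(1+s\lambda_l)\quad(s\in\C),\qquad Z_k=\sum_l\xi_l\lambda_l^k\quad(k\ge1).$$

{\rm (b)} The $\xi_l$ are independent gamma variables of shape $\beta/2$, and are independent of $(\lambda_l)$.

{\rm (c)} The sequence $\rho=(\lambda_l/\lambda_1)_{l\ge1}$ is the limit in law of $(x_{n,1}/x_{n,l})_l$ under the Cauchy chain
as $d\to\infty$, and $\lambda_1=\lim_k(e_k^\circ/{\sf e}_k(\rho))^{1/k}$ almost surely.

{\rm (d)} If $\beta=2$, the points $1/\lambda_l$ form the determinantal process with kernel \eqref{K}.
\end{thm}

The energy identity in \eqref{en} omits level $0$, so the truncated gamma weights do not map exactly to a Cauchy chain.
We therefore confine level $0$ by a spectral quantity, and show that near the wall this only rescales that level.
Let $\Phi=x_{n,d}$, the Perron eigenvalue of the positive matrix $H$. Define a probability measure on $(\R_{>0})^{Nd}$ by
$$\PP_d(da)\ \propto\ \exp\Big(-\Phi-\sum_{r\ne0}\sum_pa_{r,p}\Big)\prod_{r,p}a_{r,p}^{\vartheta_{r,p}}\frac{da_{r,p}}{a_{r,p}}.$$

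\begin{cor}\label{pf}
Under $\PP_d$, the $\xi_{r,l}$ are independent gamma variables of shape $\gamma$, independent of $x$.
The pattern $x$ has the law of $Y_dx'$, where $x'$ is the Cauchy chain and $Y_d$ is an independent gamma variable
of shape $\mathcal E({\bf d})+1$.
\end{cor}

\begin{proof}
Combine Theorems \ref{vp} and \ref{bi} with Lemma \ref{fin}, the homogeneity of $W$, and the identity
$e^{-\Phi}=\int_0^\infty e^{-y}1_{\Phi\le y}\,dy$. This also shows that $\PP_d$ is well defined.
\end{proof}

\begin{prop}\label{conv}
There are positive functions $c_d$ of $a$ with the following property. Let $a^*$ be the array $a$ with level $0$ multiplied by $c_d$.
If $f$ is a bounded continuous function of finitely many coordinates, then
$$\E_d[g(c_d)f(a^*)]-\E_d[g(c_d)]\,\E f(a)\to0\qquad(d\to\infty),$$
uniformly over measurable $g$ with $|g|\le1$. Here $\E$ refers to the independent gamma weights.
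\end{prop}

\begin{proof}
By \eqref{H}, ${\rm tr}\,H^k$ is a sum over closed sequences $(P_r)$ of positions, of length $kN$, with weight $\prod a_{r,P_r}$,
such that $P_0\le\dots\le P_n\ge\dots\ge P_N$ in each period.
As $k\to\infty$ we obtain a Markov chain $(P_r)_{r\in\Z}$, whose law $\Pr$ is invariant under the shift by $N$.
Given $P_{r-1}$ and $P_{r+1}$, the law of $P_r$ is proportional to $a_{r,\cdot}$ on the allowed interval. Moreover
$$\Phi_{r,p}:=a_{r,p}\,\partial\Phi/\partial a_{r,p}=\Phi\Pr(P_r=p).$$
Put $S_r(J)=\sum_{p\le J}a_{r,p}$, $\Theta_r(J)=\sum_{p\le J}\vartheta_{r,p}$ and $\eta_r(J)=\Phi\Pr(P_r\le J)$.
Integration by parts in $\log a_{r,p}$ gives
\begin{equation}\label{ibp}
\E_dS_r(J)\le\Theta_r(J)\quad(r\ne0),\qquad\E_d[\eta_0(J)\varphi]=\Theta_0(J)\,\E_d\varphi,
\end{equation}
for bounded $\varphi$ not depending on level $0$.

{\em Step 1.} We show that for $r\ne0$ and fixed $J$,
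\begin{equation}\label{s1}
\lim_{J'\to\infty}\ \sup_{d\ge J'}\ \E_d[S_r(J)/S_r(J')]=0 .
\end{equation}
Multiply $a_{r,p}$ by $\sigma$ and $a_{0,p}$ by $1/\sigma$, for all $p\le J'$.
A closed sequence has at least as many positions $\le J'$ on level $0$ as on level $r$.
So $\Phi$ is non-increasing in $\sigma$.
Conditionally on the orbit of this action, the law of $S=S_r(J')$ is therefore $S^{\Theta_r(J')-\Theta_0(J')}e^{-S}dS/S$
times a non-decreasing function. By \eqref{depth}, the exponent is $\gamma D_r(J')+O(1)$.
So $S_r(J')$ stochastically dominates a gamma variable whose shape tends to infinity. With \eqref{ibp} this gives \eqref{s1}.

{\em Step 2.} We show that $\E_d\eta_r(J)\to0$ for $r\ne0$ and fixed $J$. Let $0<r<n$ and $J'>J$.
The event $P_r\le J$ requires $P_0\le J$. Given all the other positions, with $P_{r+1}>J'$, it has probability at most $S_r(J)/S_r(J')$.
By \eqref{ibp},
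$$\E_d\eta_r(J)\le\E_d\eta_{r+1}(J')+\Theta_0(J)\,\E_d[S_r(J)/S_r(J')].$$
For $r=n$ the same bound holds with $J'=d$ and without the first term.
The claim follows from \eqref{s1} by downward induction from $r=n$. The levels $r>n$ are symmetric.

{\em Step 3.} Fix $J$ and let $X=S_0(J)$. Take an independent gamma variable $Y$ of shape $\Theta_0(J)$.
For $p\le J$ put $b_{0,p}=Ya_{0,p}/X$, and $b_{r,p}=a_{r,p}$ if $r\ne0$.
Use as coordinates $b$, $X$ and the $a_{r,p}$ with $p>J$. By the beta--gamma algebra, the density depends on $b$ only through
$e^{-\Phi}\prod b^{\vartheta-1}e^{-b}$. In these coordinates,
$$b_{r,p}\frac{\partial\Phi}{\partial b_{r,p}}=\Phi_{r,p}\quad(r\ne0),\qquad
b_{0,p}\frac{\partial\Phi}{\partial b_{0,p}}=\Phi\Big(\Pr(P_0=p)-\frac{a_{0,p}}X\Pr(P_0\le J)\Big).$$
The event $\{P_{-1}>J,\ P_1>J\}$ contributes zero to the last bracket.
So by Step 2 all these derivatives tend to $0$ in $L^1$.

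For $u\ge0$ let $\mathcal L(u)=\E_d[g(X)e^{-\sum u_{r,p}b_{r,p}}]$. Integration by parts in $\log b_{r,p}$ gives
$$(1+u_{r,p})\,\partial\mathcal L/\partial u_{r,p}+\vartheta_{r,p}\mathcal L=o(1),$$
uniformly in $u$ and in $|g|\le1$. Hence $\mathcal L(u)=\mathcal L(0)\prod(1+u_{r,p})^{-\vartheta_{r,p}}+o(1)$.
So $b$ converges to independent gamma variables, asymptotically independent of $X$ in the stated sense.
Now let $J=J_d\to\infty$ slowly enough and put $c_d=\Theta_0(J_d)/S_0(J_d)$.
Since $Y/\Theta_0(J_d)\to1$ in probability, the proposition follows.
\end{proof}

We next collect some facts on the gamma weights. By Chernoff's bound and Borel--Cantelli, almost surely
\begin{equation}\label{lln}
a_{r,p}/a^\circ_{r,p}\to1\qquad(p\to\infty).
\end{equation}
The loops through $(0,p)$ thus have total weight at most $Cp^{-N}$, and $|\Xi(s)|\le\prod_p(1+C|s|p^{-N})$.
So $\Xi$ is entire of order less than one, and is the locally uniform limit of $\Xi^{(d)}$. By \eqref{gr},
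$$\Xi(s)=\prod_l(1+s\bar\lambda_l),\qquad\bar\lambda_1\ge\bar\lambda_2\ge\dots>0 .$$
There are infinitely many factors, since all $e_k>0$. Again by \eqref{gr}, the measures
$\sum_l(\xi_{n,l}/x_{n,l})\delta_{1/x_{n,l}}$ of the truncated arrays converge to a measure $\nu$ on $\{0\}\cup\{\bar\lambda_l\}$
with moments $Z_1,Z_2,\dots$.

\begin{lem}\label{atom}
Almost surely $\nu(\{0\})=0$.
\end{lem}

\begin{proof}
For $s>0$ we have $\nu(\{0\})\le\int s(s+\lambda)^{-1}\nu(d\lambda)=\lim_dsR_n/Q_n$.
Let $I_0=\{n+1,\dots,N\}$, $I_1=\{n,n+2,\dots,N\}$ and $G_J=C_1\cdots C_J$.
Minors of size $m$ are non-negative for $s>0$, so Cauchy--Binet gives, for $d\ge J$,
$$sR_n/Q_n\le\max_I\ sG_J[I_1,I]/G_J[I_0,I],$$
where the brackets denote minors.

Fix $I$. Let $k$ be the least number of jumps on level $0$ in a history from $I_1$ to $I$.
Such histories all have the same total number $\ell$ of jumps.
By \eqref{lln}, the coefficient of $s^k$ in $G_J[I_1,I]$ is $O(J^{2\ell})$.
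There is a history from $I_0$ to $I_1$ with one jump on each level except $n$.
Hence there is one from $I_0$ to $I$ with $\ell+N-1$ jumps, $k+1$ of them on level $0$.
Cut $[1,J]$ into $\ell+N-1$ nearly equal intervals and make one of these jumps in each.
This shows that the coefficient of $s^{k+1}$ in $G_J[I_0,I]$ is at least $cJ^{2(\ell+N-1)}$ for large $J$.
Letting $s\to0$ gives $\nu(\{0\})=O(J^{-2(N-1)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Work under $\PP_d$, with $a^*$ as in Proposition \ref{conv}. Level $0$ enters $G$ only through the products $ta_{0,p}$,
so $T(a^*)=(c_dx,\xi)$. Write $x_l=x_{n,l}$, $\xi^*_l=\xi_{n,l}$, $\lambda^*_l=1/(c_dx_l)$ and $\rho^*_l=x_1/x_l$.
Let $Z^*_k=\sum\xi^*_l(\lambda_l^*)^k$ be the partition functions of $a^*$. Then
$$Z_2^*/Z_1^*\le\lambda_1^*,\qquad\lambda^*_l\le Z_1^*/(\xi^*_1+\dots+\xi^*_l).$$
So $(a^*,\lambda^*,\xi^*)$ is tight in the product topology. Let $(a,\lambda,\xi)$ be a subsequential limit, realized
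as an almost sure limit. Then $a$ consists of the independent gamma weights, $\lambda_1>0$ and $\lambda_l\to0$.
By Corollary \ref{pf}, the $\xi_l$ are independent gamma variables of shape $\gamma$, independent of $\rho=(\lambda_l/\lambda_1)$.

{\em No mass is lost.} The measures $\sum\xi^*_l\lambda^*_l\delta_{\lambda_l^*}$ converge to $\nu$, because their moments do.
By Lemma \ref{atom},
$$\nu=\sum_l\xi_l\lambda_l\delta_{\lambda_l},\qquad\lim_{l_0\to\infty}\lim_d\sum_{l>l_0}\xi^*_l\lambda^*_l=0 .$$
In particular each positive $\lambda_l$ is one of the $\bar\lambda_{l'}$.
By the Paley--Zygmund inequality, conditionally on $\rho^*$, the event
$\sum_{l>l_0}\xi^*_l\rho^*_l\ge\frac\gamma2\sum_{l>l_0}\rho^*_l$ has probability at least a positive constant depending only on $\gamma$.
It follows that $\sum\rho_l^*$ is tight and that $\sum\lambda^*_l\to\sum\lambda_l$ in probability.
Now $\sum\lambda_l^*$ is the total weight of the loops for $a^*$. Fatou's lemma gives
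\begin{equation}\label{tr}
\sum_l\bar\lambda_l\le\sum_l\lambda_l .
\end{equation}

{\em Eigenvalues do not merge.} Suppose that $\lambda_{i-1}>\lambda_i=\dots=\lambda_j>\lambda_{j+1}$ with positive probability, for some $i<j$.
Here $\lambda_0=\infty$ and $x_0=0$. Then there is $\eta\in(0,1)$ such that, for every $\delta>0$, the event
$$\mathcal A=\Big\{x_j\le(1+\delta)x_i,\quad x_{i-1}\le(1-\eta)x_i,\quad x_{j+1}\ge(1+\eta)x_j,\quad\sum_lx_i/x_l\le1/\eta\Big\}$$
has probability at least $\eta$ for large $d$ in the subsequence.
On $\mathcal A$, dilate $x_i,\dots,x_j$ about their mean by the factor $\Lambda=\eta/(4\delta)>1$.
This linear map moves each point by at most $\eta x_i/4$ and has Jacobian at least $\Lambda$.
It fixes $\Phi$ and increases the Vandermonde factors within the cluster.
It does not decrease the Cauchy factors, since $-\log(x+y)$ is convex in $x$.
The conditions defining $\mathcal A$ ensure that the other factors of the density are multiplied by at least a constant $c>0$,
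independent of $d$ and $\delta$. So $\PP_d(\mathcal A)\le1/(c\Lambda)$, a contradiction for small $\delta$.

The positive $\lambda_l$ are thus distinct members of the list $(\bar\lambda_l)$. By \eqref{tr} the two lists coincide.
This proves (a), uniqueness holding because $\nu$ is determined by its moments.
As $(\lambda,\xi)$ is a function of $a$, the limit does not depend on the subsequence. This gives the first part of (c).

{\em The ratios determine the scale.} Each monomial of $e_k$ is a product of the weights of $Nk$ distinct sites.
So \eqref{lln} implies $(e_k/e_k^\circ)^{1/k}\to1$. Since $e_k=\lambda_1^k{\sf e}_k(\rho)$, this completes (c).
It shows that $\lambda$ is a function of $\rho$, which gives (b).

{\em The case $\beta=2$.} Write $x=Y_dx'$ as in Corollary \ref{pf}, and put $c'_d=c_d\,\E Y_d/\sigma_d$.
Note that $Y_d/\E Y_d\to1$ in probability. The $\xi^*_l$ are now exponential, so by Proposition \ref{two} the variable
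$\sum\xi^*_l/(\sigma_dx'_l)=(c_dY_d/\sigma_d)Z_1^*$ converges in law to $Z$. Hence so does $c_d'Z_1^*$.
By Proposition \ref{conv},
$$\E_d[(c'_d)^{\iota\tau}]\,\E Z^{\iota\tau}\to\E Z^{\iota\tau}\qquad(\tau\in\R).$$
Thus $\E_d(c'_d)^{\iota\tau}\to1$ for $\tau$ near $0$, and $c_d'\to1$ in probability.
Therefore $1/\lambda_l^*=(1+o(1))\sigma_dx'_l$, and (d) follows from Proposition \ref{two}.
\end{proof}

Averaging over the $\xi_l$ gives the following.

\begin{cor}\label{cor}
For every $\beta>0$ satisfying \eqref{par} and every $s>0$,
$$\E[e^{-sZ}\mid\lambda]=\Xi(s)^{-\beta/2},\qquad\E e^{-sZ}=\E\prod_l(1+s\lambda_l)^{-\beta/2}.$$
\end{cor}

For $\beta=2$ the right side is a multiplicative functional of a determinantal process. This accounts for the
Fredholm determinant form of $\E e^{-sZ}$.

\section{Symmetric input array}\label{sym}

Let $m=n$ and $\hat\theta_j=\theta_{n+1-j}$. The reflection $(i,j)\mapsto(n+1-j,n+1-i)$ preserves the cylinder and the shapes $\vartheta$,
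and maps $(r,p)$ to $(N-r,p)$. Consider arrays with $a_{r,p}=a_{N-r,p}$. Let the $a_{r,p}$ with $0\le r\le n$ be independent,
gamma of shape $\vartheta_{r,p}$ for $0<r<n$, and $\chi^2$ with $\vartheta_{r,p}$ degrees of freedom for $r=0,n$.
Then $Z_1$ is the partition function of two polymers with a common free endpoint.
It was studied in \cite{boz}, where its law is related to the symmetric polymer of \cite[Section 5]{osz}.

The {\em symmetric Cauchy chain} has density proportional to $W(x)^{1/2}\prod_{r\le n}\prod_ldx_{r,l}/x_{r,l}$
on patterns with $x_r=x_{N-r}$ and $x_{n,d}\le1$.

\begin{thm}\label{symthm}
Assume \eqref{par}. For symmetric arrays, parts {\rm (a)--(c)} of Theorem \ref{main} hold with the symmetric Cauchy chain,
and with $\xi_l$ independent $\chi^2$ variables with $\beta/2$ degrees of freedom.

If $\beta=2$, the $\xi_l$ are thus distributed as squares of standard Gaussians, and row $n$ of the chain is the Pfaffian ensemble with density proportional to
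$\det[x_l^\tau]_{\tau\in A}\prod dx_l/x_l$ on $0<x_1<\dots<x_d<1$. For coinciding parameters this is understood as a limit.
\end{thm}

\begin{proof}
The particle--hole symmetry in the proof of Lemma \ref{deg} shows that reflecting the array exchanges $(Q_r,R_r)$ with $(Q_{N-r},R_{N-r})$.
So the bijection $T$ restricts to a bijection between symmetric arrays and symmetric pairs $(x,\xi)$.
The computation of the Jacobian applies to the restriction, with the rows $1,\dots,n$ as outputs.
Indeed, if $y_{r,l}$ vanishes on a divisor, then $x_{r,l}+x_{r',l'}$ still vanishes there for some $r'\ne r$ in $\{1,\dots,n\}$, because row $n+1$ equals row $n-1$.

Define $\PP_d$ by taking the square root of its former density with respect to $\prod da/a$.
By \eqref{en}, its image has density proportional to $W^{1/2}e^{-\Phi/2}\prod_{r=1}^{N-1}\prod_l(\xi_{r,l}^\gamma e^{-\xi_{r,l}})^{1/2}$.
This is integrable, since the exponents in Lemma \ref{fin} become $\mathcal E/2$, evaluated at symmetric vectors.
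The $\xi_{n,l}$ are $\chi^2$ with $\gamma$ degrees of freedom.

In Proposition \ref{conv} we now have $\Phi_{r,p}=\Phi_{N-r,p}$, and \eqref{ibp} is unchanged.
In Step 1, for $0<r<n$, multiply the levels $r$ and $N-r$ by $\sigma$ and level $0$ by $\sigma^{-2}$.
Then $\Phi$ is again non-increasing, and the exponent of $S$ is again $\Theta_r-\Theta_0$.
For $r=n$ use the former action; the exponent and the rate are halved. Step 2 is unchanged.
In Step 3 take $Y$ to be $\chi^2$ with $\Theta_0(J)$ degrees of freedom, and halve the shapes and rates on the levels $0$ and $n$.
Since \eqref{lln} still holds, Lemma \ref{atom} and the proof of (a)--(c) apply as written.

For $\beta=2$, integrating out the rows $r<n$ leaves the function $\Psi_n$ from the proof of Proposition \ref{two}, and here $B=A$.
The Pfaffian structure is de Bruijn's formula.
\end{proof}

\section{Periodic disorder, Dyson's chain and Painlev\'e II}\label{dyson}

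Let now the $a_{ij}$ be independent gamma variables of a single shape $\theta>0$.
Let $\Xi_L(s,\theta)$ be the generating function of sets of disjoint loops in $L$ consecutive blocks.
This is the grand canonical partition function, at fugacity $s$, of non-intersecting polymers in an environment
which is periodic in time.

\begin{thm}\label{dy}
For all $m,n\ge1$ and $s,\theta>0$, almost surely and in $L^1$,
$$\Omega(s,\theta):=\lim_{L\to\infty}\frac1L\log\Xi_L(s,\theta)=\frac\partial{\partial\theta}\log\E_\theta\,e^{-sZ},$$
where $Z$ is the partition function of the $m\times n$ log-gamma polymer of shape $\theta$.
\end{thm}

\begin{proof}
Cut a range of blocks into segments, with generating functions $\Xi^1,\Xi^2,\dots$. Then
\begin{equation}\label{cut}
0\le\log\Xi-\sum_k\log\Xi^k\le\sum_{\text{loops $\ell$ crossing a cut}}\log(1+s\,w(\ell)),
\end{equation}
where $w(\ell)$ is the weight of $\ell$.
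A loop meets at most three consecutive blocks, so boundedly many loops cross each cut.
For one loop with all shapes at least $u$, the $L^2$ norm of $\log(1+sw(\ell))$ is at most a decreasing function $\epsilon(u)$,
with $\epsilon(u)=O(u^{-N})$ as $u\to\infty$.
By \eqref{cut} and the law of large numbers, $\Omega$ exists and
$$|\Omega(s,u)-L^{-1}\E\log\Xi_L(s,u)|\le C\epsilon(u)/L .$$
In particular $\Omega$ is continuous in $u$. It is non-increasing in $u$, because gamma variables increase stochastically with their shape.

Now take the model of Section \ref{poly} with $\theta_i=\hat\theta_j=\theta/2$, and cut it into segments of $L\ge2$ blocks.
The shapes in segment $k\ge1$ lie between $\theta+(k-1)L\gamma$ and $\theta+kL\gamma$.
By monotonicity and comparison with Riemann sums, as $\gamma\to0$,
$$\E\,\gamma\sum_k\log\Xi^k\to\frac1L\int_\theta^\infty\E\log\Xi_L(s,u)\,du .$$
The segments are independent, so the variance of $\gamma\sum\log\Xi^k$ is $O(\gamma)$.
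The mean of $\gamma$ times the right side of \eqref{cut} is $O(\gamma+1/L)$.
Letting $\gamma\to0$ and then $L\to\infty$, we get $\gamma\log\Xi(s)\to\int_\theta^\infty\Omega(s,u)\,du$ in probability.
Since $\Xi(s)\ge1$ and the law of $Z$ does not depend on $\gamma$, Corollary \ref{cor} gives
$$\E_\theta\,e^{-sZ}=\exp\Big(-\int_\theta^\infty\Omega(s,u)\,du\Big).\qedhere$$
\end{proof}

For $m=n=1$ this reads $\Omega=\partial_\theta\log\big(2s^{\theta/2}K_\theta(2\sqrt s)/\Gamma(\theta)\big)$, with $K_\theta$ the Macdonald function.
This is the formula for the continued fraction with gamma coefficients \cite{ls,mtw}.

The quantity $s\,\partial_s\Omega$ is the mean number of loops per block.
Let $F_2$ be the GUE Tracy--Widom distribution function. Recall from \cite{tw} that $(\log F_2)''=-q^2$,
where $q$ is the Hastings--McLeod solution of $q''=rq+2q^3$. Let $\psi=\Gamma'/\Gamma$.

\begin{cor}\label{hm}
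Let $m=n$ and fix $\theta>0$ and $r\in\R$. Put
$$\sigma=(-\psi''(\theta/2))^{1/3},\qquad c=\psi'(\theta/2)/\sigma,\qquad s_n=\exp\big(2n\psi(\theta/2)-\sigma n^{1/3}r\big).$$
Then, as $n\to\infty$,
$$n^{-2/3}\,\Omega(s_n,\theta)\to c\,\frac{F_2'(r)}{F_2(r)},\qquad
n^{-1/3}\,s_n\partial_s\Omega(s_n,\theta)\to\frac c\sigma\,q(r)^2 .$$
\end{cor}

\begin{proof}
By \cite[Theorem 2.1]{kq}, if the shape parameters $\theta^{(n)}$ tend to $\theta$, then
$(\log Z+2n\psi(\theta^{(n)}/2))/(\sigma n^{1/3})$ converges in law to $F_2$.
Take $\theta^{(n)}=\theta+\tau n^{-2/3}$. Then, for every $\tau\in\R$,
$$\log\E_{\theta^{(n)}}e^{-s_nZ}\to\log F_2(r+c\tau).$$
By Theorem \ref{dy}, the derivative of the left side in $\tau$ is $n^{-2/3}\Omega(s_n,\theta^{(n)})$, which is non-increasing.
Derivatives of concave functions converge wherever the limit is differentiable. At $\tau=0$ this gives the first limit.
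The function $\Omega$ is convex in $\log s$, hence in $r$. So the first limit can be differentiated in $r$, which gives the second.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acq} G. Amir, I. Corwin and J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. {\em Comm. Pure Appl. Math.} 64 (2011).

\bibitem{br} J. Baik and E. M. Rains. Algebraic aspects of increasing subsequences. {\em Duke Math. J.} 109 (2001).

\bibitem{bbcw} G. Barraquand, A. Borodin, I. Corwin and M. Wheeler. Stochastic six-vertex model in a half-quadrant and half-line open asymmetric simple exclusion process. {\em Duke Math. J.} 167 (2018).

\bibitem{bb} M. Bertola and T. Bothner. Universality conjecture and results for a model of several coupled positive-definite matrices. {\em Comm. Math. Phys.} 337 (2015).

\bibitem{bgs} M. Bertola, M. Gekhtman and J. Szmigielski. The Cauchy two-matrix model. {\em Comm. Math. Phys.} 287 (2009).

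\bibitem{boz} E. Bisi, N. O'Connell and N. Zygouras. The geometric Burge correspondence and the partition function of polymer replicas. {\em Selecta Math.} 27 (2021).

\bibitem{b} A. Borodin. Stochastic higher spin six vertex model and Macdonald measures. {\em J. Math. Phys.} 59 (2018).

\bibitem{bcr} A. Borodin, I. Corwin and D. Remenik. Log-gamma polymer free energy fluctuations via a Fredholm determinant identity. {\em Comm. Math. Phys.} 324 (2013).

\bibitem{bg} A. Borodin and V. Gorin. Moments match between the KPZ equation and the Airy point process. {\em SIGMA} 12 (2016).

\bibitem{bp} A. Borodin and S. P\'ech\'e. Airy kernel with two sets of parameters in directed percolation and random matrix theory. {\em J. Stat. Phys.} 132 (2008).

\bibitem{bdf} A. Braverman, G. Dobrovolska and M. Finkelberg. Gaiotto--Witten superpotential and Whittaker D-modules on monopoles. arXiv:1406.6671.

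\bibitem{cc} M. Cafasso and T. Claeys. Biorthogonal measures, polymer partition functions, and random matrices. Preprint (2024).

\bibitem{cosz} I. Corwin, N. O'Connell, T. Sepp\"al\"ainen and N. Zygouras. Tropical combinatorics and Whittaker functions. {\em Duke Math. J.} 163 (2014).

\bibitem{de} I. Dumitriu and A. Edelman. Matrix models for beta ensembles. {\em J. Math. Phys.} 43 (2002).

\bibitem{dy} F. J. Dyson. The dynamics of a disordered linear chain. {\em Phys. Rev.} 92 (1953).

\bibitem{fkmm} M. Finkelberg, A. Kuznetsov, N. Markarian and I. Mirkovi\'c. A note on a symplectic structure on the space of $G$-monopoles. {\em Comm. Math. Phys.} 201 (1999).

\bibitem{ims1} T. Imamura, M. Mucciconi and T. Sasamoto. Skew RSK dynamics: Greene invariants, affine crystals and applications to $q$-Whittaker polynomials. {\em Forum Math. Pi} 11 (2023).

\bibitem{ims2} T. Imamura, M. Mucciconi and T. Sasamoto. Solvable models in the KPZ class: approach through periodic and free boundary Schur measures. arXiv:2204.08420.

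\bibitem{is} T. Imamura and T. Sasamoto. Determinantal structures in the O'Connell--Yor directed random polymer model. {\em J. Stat. Phys.} 163 (2016).

\bibitem{im} N. Iwahori and H. Matsumoto. On some Bruhat decomposition and the structure of the Hecke rings of $p$-adic Chevalley groups. {\em Publ. Math. IH\'ES} 25 (1965).

\bibitem{kls} J. Kohlenberg, H. Lundmark and J. Szmigielski. The inverse spectral problem for the discrete cubic string. {\em Inverse Problems} 23 (2007).

\bibitem{kq} A. Krishnan and J. Quastel. Tracy--Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder. {\em Ann. Appl. Probab.} 28 (2018).

\bibitem{lp} T. Lam and P. Pylyavskyy. Total positivity for loop groups II: Chevalley generators. {\em Transform. Groups} 18 (2013).

\bibitem{ls} G. Letac and V. Seshadri. A characterization of the generalized inverse Gaussian distribution by continued fractions. {\em Z. Wahrsch. Verw. Gebiete} 62 (1983).

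\bibitem{mtw} J. Marklof, Y. Tourigny and L. Wolowski. Explicit invariant measures for products of random matrices. {\em Trans. Amer. Math. Soc.} 360 (2008).

\bibitem{osz} N. O'Connell, T. Sepp\"al\"ainen and N. Zygouras. Geometric RSK correspondence, Whittaker functions and symmetrized random polymers. {\em Invent. Math.} 197 (2014); arXiv:1210.5126.

\bibitem{rr} J. A. Ram\'irez and B. Rider. Diffusion at the random matrix hard edge. {\em Comm. Math. Phys.} 288 (2009).

\bibitem{ss} B. E. Sagan and R. P. Stanley. Robinson--Schensted algorithms for skew tableaux. {\em J. Combin. Theory Ser. A} 55 (1990).

\bibitem{s} T. Sepp\"al\"ainen. Scaling for a one-dimensional directed polymer with boundary conditions. {\em Ann. Probab.} 40 (2012).

\bibitem{tw} C. A. Tracy and H. Widom. Level-spacing distributions and the Airy kernel. {\em Comm. Math. Phys.} 159 (1994).

\end{thebibliography}

\end{document}
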